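\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\GamL}{\Gamma\mathrm{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
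\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\gr}{gr}

\title{One Chromatic Height Controls Fusion at All Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $n$ such that, for every prime $p$, a subgroup of index prime to $p$ in a finite group controls $p$-fusion as soon as it controls the fusion of commuting $n$-tuples of $p$-elements. As a corollary, a homomorphism of finite groups that induces an isomorphism on Morava $K$-theory of height $n$ induces one on mod $p$ cohomology. Benson, Grodal and Henke proved this for heights at least the $p$-rank, and speculated that their bound is nearly optimal. We also show that every finite group has an abelian $p$-subgroup, with an absolutely bounded number of generators, whose centralizer is $p$-nilpotent.
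\end{abstract}

\section{Introduction}

A subgroup $H$ of a finite group $G$, containing a Sylow $p$-subgroup $S$, \emph{controls $p$-fusion} if $\Hom_H(P,S)=\Hom_G(P,S)$ for all $P\leq S$. By a theorem of Mislin \cite{mislin}, this happens exactly when $H$ and $G$ have the same mod $p$ cohomology. This article is about how few subgroups $P$ need to be tested.

Benson, Grodal and Henke \cite{bgh} proved that abelian subgroups suffice. Using the character theory of Hopkins, Kuhn and Ravenel \cite{hkr}, they deduced that mod $p$ cohomology may be replaced by rational Morava $E$-theory of any height at least the $p$-rank of $G$. They showed that height $1$ is not enough, and speculated that the $p$-rank might be close to the optimal bound. Their theorem has been refined by Henke and Liao \cite{hl} and by Wang, Xu and Zhang \cite{wxz}, but neither refinement bounds the rank of the subgroups being tested. Height $1$ does suffice when $H=S$ (see \cite{csv}), and height $2$ suffices when $S$ is abelian, because coprime linear groups have bases of size two \cite{hp}.

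Our main result is that the height required depends neither on the group nor on the prime.

\begin{thma}\label{thm:main} There is an absolute constant $n$ with the following property. Let $p$ be a prime, let $G$ be a finite group, and let $H$ be a subgroup containing a Sylow $p$-subgroup $S$ of $G$. If $\Hom_H(A,S)=\Hom_G(A,S)$ for every abelian subgroup $A$ of $S$ with at most $n$ generators, then $H$ controls $p$-fusion in $G$.
\end{thma}

In topological terms we get the following.

\begin{cora}\label{cor:height} There is an absolute constant $n$ such that, for every prime $p$ and every homomorphism $\phi:H\to G$ of finite groups, the following are equivalent:
\begin{enumerate}
\item $\phi$ induces an isomorphism on mod $p$ cohomology;
\item $\phi$ induces an isomorphism $K(n)^*(BG)\to K(n)^*(BH)$;
\item $\phi$ induces an isomorphism $E_n^*(BG)[1/p]\to E_n^*(BH)[1/p]$;
\item $\phi$ induces a bijection on conjugacy classes of commuting $n$-tuples of $p$-elements; and
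\item the kernel of $\phi$ and the index of its image are prime to $p$, and the image controls $p$-fusion.
\end{enumerate}
\end{cora}

Along the way we prove a statement about a single group.

\begin{thma}\label{thm:nilp} There is an absolute constant $n$ such that, for every prime $p$, every finite group $G$ has an abelian $p$-subgroup $A$, with at most $n$ generators, for which $C_G(A)$ has a normal $p$-complement.
\end{thma}

Both theorems rest on the case of a normal Sylow subgroup.

\begin{thma}\label{thm:coprime} There is an absolute constant $n$ such that, for every prime $p$, if a $p'$-group $K$ acts faithfully on a $p$-group $Q$, then there are commuting elements $x_1,\dots,x_n$ of $Q$ whose centralizer in $QK$ lies in $Q$.
\end{thma}

For abelian $Q$ this follows from the base size theorem of \cite{hp}. In general the $x_i$ have to be chosen one at a time, each inside the centralizer of its predecessors. If each step saw only an arbitrary faithful module, then groups such as $\Fp^\times\wr\Sym(p-1)$ and their subgroups would make it hard to keep the number of steps independent of $p$. We get round this in Section \ref{sec:coprime} by choosing each element along a whole chief series of $Q$, so that the modules that occur later are constituents of those already treated.

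The proofs use the classification of the finite simple groups. We have not computed the constants, and we do not know whether Theorem \ref{thm:main} holds with $n=2$, or for all saturated fusion systems.

After three preparatory sections, we construct $p$-elements of simple groups with small centralizers in Section \ref{sec:simple}, and vectors with small stabilizers in Section \ref{sec:vectors}. Theorem \ref{thm:coprime} is proved in Section \ref{sec:coprime} and extended to groups of characteristic $p$ in Section \ref{sec:charp}. The last two sections contain the proofs of Theorems \ref{thm:main} and \ref{thm:nilp}, and the corollaries.

\section{Definitions and Notation}

We follow \cite{ako} for fusion, and \cite{gls2,gls3} for finite groups. Groups act on the right, and $K_v$ is the stabilizer of $v$ in $K$. Logarithms are to base $2$ unless stated otherwise. The words `bounded' and `large', and the notation $O(\cdot)$, always refer to absolute constants, independent of $p$.

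A group $G$ has \emph{characteristic $p$} if $C_G(\Orth_p(G))\leq \Orth_p(G)$. This property passes to normal subgroups, to overgroups of $\Orth_p(G)$, and to centralizers of $p$-subgroups. A group $G$ has no $p$-components if and only if $G/\Orth_{p'}(G)$ has characteristic $p$.

\begin{defn} Let $G$ act transitively on a set $\Omega$ of size prime to $p$. A $p$-subgroup $P$ is a \emph{witness} if $C_G(P)$ has more than one orbit on the fixed points $\Omega^P$. A subgroup is \emph{active} if it is contained in a witness.
\end{defn}

Let $H$ be a point stabilizer and $S$ a Sylow $p$-subgroup of $H$. A subgroup $P\leq S$ is a witness precisely when $\Hom_H(P,S)\neq\Hom_G(P,S)$. Theorem \ref{thm:main} therefore says that if there is a witness, then there is an abelian witness with boundedly many generators. We also see that witnesses are unaffected by factoring out $\Orth_{p'}(G)$.

\begin{defn} For $c\geq 5$, let $\E_c$ be the class of finite groups having no section isomorphic to $A_{cp}$ or to $\PSL_c(p)$.
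\end{defn}

This class is closed under sections and extensions, and contains all $p'$-groups.

\begin{defn} A sequence $x_1,\dots,x_n$ in $G$ is a \emph{core sequence} if $x_i\in \Orth_p(C_G(x_1,\dots,x_{i-1}))$ for all $i$. It is \emph{complete} if $C_G(x_1,\dots,x_n)$ is a $p$-group.
\end{defn}

A core sequence for a normal subgroup of $G$ is also one for $G$.

For a non-abelian simple group $L$, let $r(L)$ be the least $d$ such that $L$ is a section of a finite subgroup of $\PGL_d(F)$ for some field $F$. We call $L$ \emph{$a$-moderate} if it is of Lie type in characteristic $p$, or has a faithful representation of degree at most $p^a$ in some characteristic other than $p$. Finally, $\gamma(g)$ denotes the largest dimension of an eigenspace of a linear map $g$, over the algebraic closure.

\section{Results from the Literature}

We use Alperin's fusion theorem, the O'Nan--Scott theorem, the Lang--Steinberg theorem and the standard results on coprime action without reference. Apart from Mislin's theorem, the one result on control of fusion that we need is the following.

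\begin{lem}[{\cite[Main Lemma 2.4 and Step 2 of its proof]{bgh}}]\label{lem:bgh} Let $\F_0\leq\F$ be saturated fusion systems on $S$. Let $R$ be $\F$-centric and fully $\F$-normalized, with $\Aut_{\F_0}(R')=\Aut_\F(R')$ whenever $R<R'\leq N_S(R)$.
\begin{enumerate}
\item If $R_0\trianglelefteq R$ and $\Hom_{\F_0}(R_0,S)=\Hom_\F(R_0,S)$, then $\Aut_\F(R)=\gen{\Aut_{\F_0}(R),C_{\Aut_\F(R)}(R_0)}$.
\item If $R<S$ and $\Out_{\F_0}(R)<\Out_\F(R)$, then the former is strongly $p$-embedded in the latter.
\end{enumerate}
\end{lem}

The next theorem collects four facts of local group theory.

\begin{thm}\label{thm:local} Let $G$ be a finite group.
\begin{enumerate}
\item ($L$-balance \cite{gls2}.) If $\Orth_{p'}(G)=1$ and $A$ is a $p$-subgroup, then all $p$-components of $C_G(A)$ lie in $E(G)$.
\item (Borel--Tits \cite[Section 3.1]{gls3}.) If $G$ is simple of Lie type in characteristic $p$, then the centralizer of a non-trivial $p$-subgroup has no $p$-components.
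\item (\cite[Theorem 7.6.1]{gls3}.) If $G$ has a strongly $p$-embedded subgroup, then its Sylow $p$-subgroups have bounded derived length.
\item (\cite{hh,bry,ks}.) If the Sylow $p$-subgroups of $G$ have bounded derived length, then $G$ has a normal series of bounded length, each factor of which is a $p$-group, a $p'$-group, or a direct product of non-abelian simple groups of order divisible by $p$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:perm} Let $\Sigma$ be a transitive group of degree $t$, with no alternating section of degree greater than $M\geq 5$.
\begin{enumerate}
\item The points have a colouring with at most $48M$ colours that is preserved only by the identity.
\item If $\Sigma$ is primitive and $t>\max(M,24)$, then $|\Sigma|\leq t^{M+1+\log t}$, and every non-identity element moves at least $2(\sqrt t-1)$ points.
\end{enumerate}
\end{thm}

Part (i) combines the bound $48|\Sigma|^{1/t}$ for the distinguishing number \cite{dhm} with the bound $|\Sigma|\leq M^{t-1}$ of \cite{maroti}. Part (ii) follows from \cite[Theorem 1.1]{maroti} and \cite{ls}.

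We also need some facts about simple groups. Recall that a group of Lie type of rank $k$ involves an alternating group of degree at least $k-O(1)$.

\begin{thm}\label{thm:simple} Let $L$ be a non-abelian simple group.
\begin{enumerate}
\item (\cite{ft}, \cite[Section 5.3]{kl}.) The group $L$ embeds in $\PGL_{r(L)}(F)$ for some field $F$. We have $r(A_m)=m-2$ for $m\geq 9$, and the alternating sections of a group of Lie type of rank $k$ have degree $O(k)$.
\item (\cite[Sections 5.3, 5.4]{kl}.) Let a covering group of $L$ have a non-trivial absolutely irreducible representation of degree $d$ over $\mathbb F_q$, where $p\mid q$. If $L$ is of Lie type in characteristic other than $p$, then its rank is $O(\log d)$ and $\log|L|=O(\log^2d)$. If $L$ is of Lie type in characteristic $p$ and of bounded rank, then $\log_q|L|=O(\log d)$.
\item (\cite{gs}.) There is a number $\alpha(L)$ such that any non-identity element has $\alpha(L)$ conjugates generating $L$. We may take $\alpha(A_m)\leq m$, and $\alpha(L)=O(k)$ for $L$ of Lie type of rank $k$.
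\item (\cite{rasala}, with Schur's bound for spin degrees.) For large $m$, an irreducible complex representation of $2\cdot A_m$ of degree at most $m^4$ is a representation of $A_m$ in which $A_{m-4}$ fixes a non-zero vector.
\item (\cite{fos}.) For large $m\geq p$, the group $A_m$ has a regular orbit on every non-trivial irreducible $\Fp A_m$-module other than the fully deleted permutation module.
\item If $L$ has no alternating section of degree greater than $p^{O(1)}$, then $L$ is $a$-moderate for a bounded $a$. If $L\in\E_c$ is of Lie type in characteristic $p$, then its rank is $O(c)$.
\end{enumerate}
\end{thm}

Part (vi) is immediate from the classification, using permutation and adjoint representations.

\section{Preliminary Results}

In the first three results $G$ acts transitively on a set $\Omega$ of size prime to $p$, with point stabilizer $H$, and $S$ is a Sylow $p$-subgroup of $H$. We begin by showing that a failure of control survives in the centralizer of an active subgroup. The proof climbs a chain of normalizers, a method used to extend morphisms in \cite[Section 5]{craven} and in \cite[Section 2]{bgh}.

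\begin{prop}\label{prop:persist} If $A$ is active but not a witness, then the transitive action of $C_G(A)$ on $\Omega^A$ has a witness. If $R$ is any witness for this action, then $AR$ is a witness for $G$.
\end{prop}
\begin{proof} We have $|\Omega^A|\equiv|\Omega|\bmod p$, and the last statement is clear. Call a $p$-subgroup $B$ \emph{inert} if $BR$ is not a witness for any $p$-subgroup $R$ of $C_G(B)$. It suffices to show that if $B$ is inert and is normal in a $p$-group $B_1$, then $B_1$ is inert, for then no overgroup of an inert subgroup is a witness.

Put $C=C_G(B)$ and $X=CB_1$, and let $\omega\in\Omega^B$. As $C$ is transitive on $\Omega^B$, we have $X/C\cong X_\omega/C_\omega$. Since $C_\omega$ controls $p$-fusion in $C$, these two groups have the same mod $p$ cohomology. By the Lyndon--Hochschild--Serre spectral sequence so do $X_\omega$ and $X$. By Mislin's theorem, the action of $X$ on $\Omega^B$ has no witness. Hence $C_X(B_1R)$ is transitive on $\Omega^{B_1R}$ for every $p$-subgroup $R$ of $C_G(B_1)$, as needed.
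\end{proof}

\begin{prop}\label{prop:fstar} Suppose that $\Orth_{p'}(G)=1$ and that there is a witness, and let $L_1,\dots,L_k$ be the components of $G$. There is an active subgroup $\Orth_p(G)P_1\cdots P_k$, where each $P_i$ is a Sylow or essential $p$-subgroup of $L_i$.
\end{prop}
\begin{proof} Put $N=F^*(G)$ and $T=S\cap N$. By the Frattini argument, and Alperin's theorem applied to each $L_i$, the $G$-fusion in $T$ is generated by automorphisms of subgroups of the stated form. So if some subgroup of $T$ is a witness, one of these is a witness. Assume that no subgroup of $T$ is a witness. We show that $T$ is active.

Choose $R\leq S$ of largest order subject to being centric and fully normalized in $\F_S(G)$, with $\Aut_H(R)\neq\Aut_G(R)$. By Alperin's theorem, Lemma \ref{lem:bgh} applies to $R$. As $R$ is a witness, we may suppose that $T\not\leq R$. Then $\Out_H(R)$ is strongly $p$-embedded in $\Out_G(R)$, and $\Out_T(R)\neq1$.

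Put $R_0=R\cap N$ and $Y=C_{\Aut_G(R)}(R_0)$. The group $Y\cap\Aut_N(R)$ acts trivially on $R_0$ and on $R/R_0$. It is therefore a normal $p$-subgroup of $\Aut_G(R)$, and lies in $\Inn(R)$. Thus the image of $Y$ in $\Out_G(R)$ centralizes $\Out_T(R)$, and so lies in $\Out_H(R)$. Since $R_0$ is not a witness, Lemma \ref{lem:bgh}(i) gives $\Aut_G(R)=\Aut_H(R)$, a contradiction.
\end{proof}

Let $\Bbbk$ be an algebraically closed field of characteristic $p$. Write $X(A)$ for the Brauer quotient of a $p$-permutation module $X$ at $A$. Recall that $(\Bbbk\Omega)(A)=\Bbbk\Omega^A$ and that $\dim X(A)\equiv\dim X\bmod p$.

\begin{lem}\label{lem:induced} Let $G_1\leq G$, and let $X$ be a $\Bbbk G_1$-module such that $\Bbbk\oplus\Ind_{G_1}^GX$ is a summand of $\Bbbk\Omega$. If $A$ is a $p$-subgroup of $G_1$ and $C_{G_1}(A)$ fixes a non-zero vector of $X(A)$, then $A$ is a witness.
\end{lem}
\begin{proof} By the Mackey formula, the module induced from $X(A)$ to $C_G(A)$ is a summand of $(\Ind X)(A)$. Hence the fixed space of $C_G(A)$ on $\Bbbk\Omega^A$ has dimension at least $2$.
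\end{proof}

We end the section with two lemmas on linear groups.

\begin{lem}\label{lem:eigen} Let $g\in\GL(U)$, where $U$ is a vector space over a field $F$, and let $X$ be a finite subgroup of $\GL(U)$ whose derived subgroup centralizes $g$. Every non-abelian simple section of $X$ is a section of $\GL_{\gamma(g)}(\bar F)$. If $F$ has characteristic $p$ and $\gamma(g)=O(1)$, or has another characteristic and $\gamma(g)=O(p)$, then $X\in\E_c$ for a bounded $c$.
\end{lem}
\begin{proof} The derived subgroup preserves the filtration of each generalized eigenspace by the kernels of the powers of $g-\lambda$. The factors of this filtration have dimension at most $\gamma(g)$, which proves the first statement.

By Theorem \ref{thm:simple}(i), the alternating sections of $X$ have degree $O(\gamma(g))$. This settles characteristic $p$, since $\PSL_c(p)$ involves $A_c$. In the other case $p$-subgroups of $\GL_{\gamma(g)}(\bar F)$ are monomial, so have derived length at most $1+\log_p\gamma(g)=O(1)$. The Sylow $p$-subgroups of $\PSL_c(p)$ have derived length at least $\log c$.
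\end{proof}

\begin{lem}\label{lem:compress} Let $B$ be an abelian $p$-subgroup of $\GL_d(F)$, where $d\leq p^a$ and $F$ does not have characteristic $p$. Some subgroup of $B$ with at most $2a$ generators has the same centralizer as $B$.
\end{lem}
\begin{proof} Two distinct weights of $B$ agree on $2a$ random elements with probability at most $p^{-2a}$. There are fewer than $p^{2a}$ pairs of weights, so some choice of elements separates them all.
\end{proof}

\section{$p$-Elements of Simple Groups}\label{sec:simple}

In this section $L$ is a non-abelian simple group. Sporadic groups, alternating groups of bounded degree and groups of Lie type of bounded rank all lie in $\E_c$ and are $a$-moderate, for bounded $c$ and $a$. The results below are trivial for them, so in the proofs we assume that $L$ is alternating of large degree or classical of large dimension.

For $j\geq 1$, let $s_j$ be the direct sum of two companion matrices of the $p^j$th cyclotomic polynomial. It has determinant $1$ and size $2(p-1)p^{j-1}$. In characteristic other than $p$, its eigenvalues have order $p^j$ and multiplicity $2$.

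\begin{prop}\label{prop:coset} There is a constant $c$ such that, for every $p$-element $a$ of $\Aut(L)$, the coset $La$ contains a $p$-element $y$ with $C_L(y)\in\E_c$.
\end{prop}
\begin{proof} If $L=A_m$, take cycles according to the $p$-adic expansion of $m-2$, with a transposition added if parity requires it.

So let $L$ be classical. Write $L=(\mathbf G^F)'$ with $\mathbf G$ adjoint, and let $\varphi$ be the standard Frobenius map. Let $\tau$ be the graph automorphism of order $2$ if there is one, and $1$ otherwise. Thus $F=\varphi^f$ or $\varphi^f\tau$; put $q$ for the size of the field fixed by $\varphi^f$. Let $U$ be the natural module, replaced in type $A$ by its sum with its dual. Elements of $\mathbf G\gen\tau$ lift to linear maps of $U$, and we apply $\gamma$ to these lifts. Say that $y$ is \emph{thin} if $\gamma(y)=O(1)$ when $p\mid q$, and $\gamma(y)=O(p)$ otherwise. By Lemma \ref{lem:eigen}, it suffices to find $y$ with a thin power.

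\medskip\noindent\textbf{Step 1}: \textit{If $a\in\mathbf G^F\gen\tau$, then $La$ contains a thin $p$-element.} Let $Y\cong\SL_k(q)$ consist of the matrices $\mathrm{diag}(g,g^{-\mathrm T},I)$, where the identity block has bounded size and the basis is hyperbolic if there is a form. On $U$, the group $Y$ acts as a sum of at most four natural or dual modules and boundedly many trivial ones. The cosets of $L$ in $\mathbf G^F\gen\tau$ are represented by products of the following maps, all of which centralize $Y$:
\begin{itemize}
\item maps supported on the last block;
\item similarities that are scalar on the first two blocks;
\item in type $A$, the inverse transpose composed with the swap of the first two blocks.
\end{itemize}
Taking a $p$-part, we may assume that $a$ centralizes $Y$.

If $p\mid q$, let $s\in Y$ be regular unipotent. Otherwise let $s$ be a sum of fewer than $p$ copies of each $s_j$ and an identity matrix of size less than $2p$. On each non-trivial homogeneous component of $Y$, the map $as$ is the tensor product of a matrix of size at most $4$ with $s$ or its dual. Hence $as$ is thin.

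\medskip\noindent\textbf{Step 2}: \textit{The general case.} This is Shintani descent. We may replace $a$ by another generator of $\gen a$. If Step 1 does not apply, we may therefore assume that $a\in\mathbf G^F\sigma$, where $\sigma\in\gen{\varphi,\tau}$ is a Steinberg map and $k$ is a power of $p$, and either $F=\sigma^k$, or $p=2$ and $F=\sigma^k\tau$.

Consider commuting pairs $(F',\sigma')\in\mathbf GF\times\mathbf G\sigma$. By the Lang--Steinberg theorem, each is $\mathbf G$-conjugate to one with $F'=F$, and also to one with $\sigma'=\sigma$. The commutator of lifts of $F'$ and $\sigma'$ to the simply connected cover lies in the centre $Z$, and its class in $Z/[Z,F][Z,\sigma]$ is invariant under conjugation. Since $\mathbf G^F/L\cong Z/[Z,F]$, the invariant of $(F,\sigma')$ determines the coset $L\sigma'$ up to $\mathbf G^F$-conjugacy. Likewise, the invariant of $(F',\sigma)$ depends only on $(\mathbf G^\sigma)'F'$.

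Conjugate $(F,a)$ to $(w\sigma^k,\sigma)$. Then $w\in\mathbf G^\sigma\gen\tau$ is a $p$-element, because $w^{-1}$ corresponds to the automorphism $a^k$. By Step 1 there is a thin $p$-element $w_1$ in $(\mathbf G^\sigma)'w$. The pair $(w_1\sigma^k,\sigma)$ has the same invariant as $(F,a)$, so is conjugate to some $(F,y)$ with $y\in La$. The automorphism $y^k$ is induced by a conjugate of $w_1^{-1}$, so $y$ is a $p$-element with a thin power.
\end{proof}

\begin{cor}\label{cor:topdown} Let $N\trianglelefteq G$. Every $p$-element of $G/N$ lifts to a $p$-element $x$ of $G$ with $C_N(x)\in\E_c$.
\end{cor}
\begin{proof} By induction along a chief series we may assume that $N$ is a non-abelian minimal normal subgroup. Take any $p$-element $x$ lifting the given one. For each orbit of $\gen x$ on the simple factors of $N$, choose a factor $L$ in it, and let $\ell$ be the length of the orbit. Multiplying $x$ by an element of $L$, we may arrange for $x^\ell$ to act on $L$ as the element $y$ of Proposition \ref{prop:coset}. The new $x$ is a $p$-element modulo both $N$ and $C_G(N)$, so is a $p$-element. Its centralizer in $N$ is isomorphic to the product of the groups $C_L(y)$.
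\end{proof}

\begin{prop}\label{prop:twopoints} There is a constant $c$ such that, if $L$ acts transitively on a set $\Delta$ with $|\Delta|>1$ prime to $p$, then some $p$-element $x$ with $C_L(x)\in\E_c$ fixes at least two points.
\end{prop}
\begin{proof} First let $L$ be classical in characteristic $p$, and let $\delta$ be a point fixed by the standard Sylow $p$-subgroup $S$. As $L$ is generated by $S$ and the negative simple root subgroups, one of the latter, say the $i$th, moves $\delta$. The unipotent radical of the $i$th minimal parabolic subgroup then fixes at least two points. It contains a regular unipotent element of the Levi subgroup spanned by the other simple roots. This element has boundedly many Jordan blocks, so Lemma \ref{lem:eigen} applies.

In the other cases let $U$ be the natural set or space. For a subset or non-degenerate subspace $U'$, let $L(U')$ be the corresponding alternating or classical subgroup. (For linear groups, `orthogonal' refers to a chosen direct decomposition. For sets it means disjoint, and dimension means size.) A \emph{block of type $j$} is a pair $(E,y)$ of one of the following kinds:
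\begin{itemize}
\item a set of size $d_j=2p^j$ with a product of two $p^j$-cycles;
\item a space of dimension $d_j=4(p-1)p^{j-1}$, hyperbolic if there is a form, on which $y$ acts as the sum of $s_j$ and its dual.
\end{itemize}
Call $x$ \emph{good} if it is an orthogonal sum of at most $16p+2$ blocks of each type and an identity map of dimension less than $8d_1$. A good element has $O(p)$ cycles of each length, or has $\gamma(x)=O(p)$, so its centralizer lies in $\E_c$ for a bounded $c$. Suppose, for a contradiction, that each good element fixes exactly one point.

Starting from $U'=U$, repeatedly split off from $U'$ a block of type $j$, where $j$ is largest with $8d_j\leq\dim U'$. Continue for as long as possible. At most $8p$ blocks of each type are used. At any stage, let $x_0$ be the sum of the blocks removed so far. We claim that $x_0$ and $L(U')$ have a common fixed point, and argue by induction on $\dim U'$.

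If the process has ended, then $x_0$ is good and commutes with $L(U')$, which proves the claim. Otherwise choose two orthogonal blocks $(E_1,y_1)$ and $(E_2,y_2)$ of the next type in $U'$, and write $U'=E_1\perp E_2\perp U''$. By induction, $x_0y_i$ and $L(E_{3-i}\perp U'')$ fix a point $\delta_i$, for $i=1,2$. Let $z$ be the result of running the whole process on $U''$. The element $x_0y_1y_2z$ is good and fixes both points, so $\delta_1=\delta_2$. Since $\dim U''\geq 24$, the groups $L(E_1\perp U'')$ and $L(E_2\perp U'')$ generate $L(U')$. Hence $L(U')$, which contains $y_1$, fixes $\delta_1$, and so does $x_0$.

Taking $U'=U$ in the claim, $L$ fixes a point, which is absurd.
\end{proof}

From now on we fix a constant $c$ that works in both propositions, and write $\E=\E_c$.

The last result of this section concerns essential subgroups. The analysis follows the description of radical subgroups in \cite{af} and \cite{an}, but we need only a rough form of it.

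\begin{prop}\label{prop:essential} There is a constant $a$ such that every Sylow or essential $p$-subgroup of $L$ contains an element $x$ for which the simple quotients of the $p$-components of $C_L(x)$ are $a$-moderate.
\end{prop}
\begin{proof} If $L$ is of Lie type in characteristic $p$, take $x=1$. If $L=A_m$, the subgroup contains the centre of a Sylow $p$-subgroup, and hence an element of order $p$ with at most $\max(p-1,3)$ fixed points. Its centralizer has no $p$-components.

So let $L$ be classical in characteristic other than $p$. Let $U$ be the natural module, over a field of order $q$, and let $I=I(U)$ be the full isometry group (the general linear group, if there is no form). Put $\hat L=I'$, so that $I/\hat L$ is abelian with at most two generators. The given subgroup is the image of a Sylow or essential subgroup $P$ of $\hat L$. By Lemma \ref{lem:eigen} and Theorem \ref{thm:simple}(i), (vi), it suffices to find $x\in P$ with $\gamma(x)\leq p^{O(1)}$.

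\medskip\noindent\textbf{Step 1}: \textit{Passing to $I$.} Let $X$ be the preimage in $N_I(P)$ of $\Orth_p(\Aut_I(P))$, and let $\hat P$ be a Sylow $p$-subgroup of $X$. Put $N=N_I(\hat P)$ and $W=\Out_I(\hat P)$. Since $X\cap\hat L=PC_{\hat L}(P)$, we have $\hat P\cap\hat L=P$. Thus $N\leq N_I(P)$, and $\hat P$ is centric in $I$. By the Frattini argument, $W$ is an extension of a $p'$-group by $\Aut_I(P)/\Orth_p(\Aut_I(P))$. Hence $\Orth_p(W)=1$, so $\hat P=\Orth_p(N)$, and $\hat P$ contains every $p$-subgroup of $I$ normalized by $N$.

Moreover, $W$ has a normal subgroup $W_0$ that is a $p'$-group or has a strongly $p$-embedded subgroup, and $W/W_0$ is abelian with at most two generators. This has two consequences.
\begin{itemize}
\item[(a)] The Sylow $p$-subgroups of $W$ have bounded derived length, by Theorem \ref{thm:local}(iii).
\item[(b)] No normal subgroup of $W$ is a direct product of six groups of order divisible by $p$.
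\end{itemize}
For (b), group the factors into two triples. The product of each triple meets $W_0$ in a normal subgroup of order divisible by $p$. A strongly $p$-embedded subgroup of $W_0$ would then meet the direct product of these two normal subgroups in a strongly $p$-embedded subgroup. Such a direct product has none.

\medskip\noindent\textbf{Step 2}: \textit{The structure of $\hat P$.} Put $U_0=C_U(\hat P)$. As $\hat P$ is centric, $I(U_0)$ is a $p'$-group, so $\dim U_0=O(p)$. Write $U_0^\perp$ as an orthogonal sum of subspaces $U_b$ permuted by $N$, with as many summands as possible. Let $N_b$ and $R_b$ be the groups induced on $U_b$ by its stabilizers in $N$ and $\hat P$. Then $R_b\neq 1$, as $\hat P$ fixes no non-zero vector of $U_0^\perp$.

By maximality, each normal $p$-subgroup of $N_b$ has a single irreducible constituent on $U_b$, up to duality. In particular, every characteristic abelian subgroup of $R_b$ is cyclic.

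The product of the $R_b$ is normalized by $N$, so lies in $\hat P$. So does the product of the projections of $\hat P$ to its orbits on the $U_b$. Therefore
\[ \hat P=\prod_j R_j\wr\Sigma_j,\]
where $j$ runs over these orbits, $R_j=R_b$ for a chosen $b$ in the $j$th orbit, and $\Sigma_j$ is a transitive $p$-group. The elements of $N$ that fix every orbit give a normal subgroup
\[ \prod_j \bigl(\Out_{I(U_b)}(R_j)\times N_{\Sym}(\Sigma_j)/\Sigma_j\bigr)\]
of $W$. None of these factors has a non-trivial normal $p$-subgroup, and $R_j$ is centric in $I(U_b)$. By \cite[Section 2]{af}, $\Sigma_j$ is an iterated wreath product of regular elementary abelian groups, of orders $p^{c_{ji}}$ say, and $N_{\Sym}(\Sigma_j)/\Sigma_j=\prod_i\GL_{c_{ji}}(p)$.

\medskip\noindent\textbf{Step 3}: \textit{We have $\dim U_b\leq p^{O(1)}$.} Write $R=R_b$. By P.~Hall's theorem, $R=E\circ C$, where $E$ is extraspecial of order $p^{1+2k}$ (or $k=0$), and $C$ is cyclic, dihedral, semidihedral or quaternion. Let $\gen y$ be $C$ in the first case, and its cyclic subgroup of index $2$ otherwise. The faithful irreducible characters of $R$ have degree at most $2p^k$, and vanish outside $\gen y$.

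The $R$-module $U_b$ carries at most two equivalence classes of non-degenerate invariant forms of the given kind. So $\Aut_{I(U_b)}(R)$ has index at most $2$ in the group $\mathfrak A$ of automorphisms that fix the isomorphism type of this module.

The group $\mathfrak A$ contains the automorphisms of $E$ that centralize $Z(E)$, and these involve $\SL_{k-1}(p)$. By (a), $k$ is bounded.

Put $s=q^{2(p-1)}$. The group $\mathfrak A$ also contains the automorphism $\beta$ that sends $y$ to $y^s$, and fixes $E$ and, if $C\neq\gen y$, a generator of $C$ outside $\gen y$. As $\beta$ is trivial on $R/\Phi(R)$, its square lies in $\Orth_p(\Aut_{I(U_b)}(R))=\Inn(R)$. Hence $\beta^4$ fixes $y$, and the eigenvalues of $y$ lie in the field of order $s^4$. The irreducible constituents of $U_b$ therefore have dimension at most $16p^{k+1}$.

Finally, the centralizer of $R$ in $I(U_b)$ is a classical group whose dimension is the multiplicity of a constituent. Its Sylow $p$-subgroup is central, so this multiplicity is $O(p)$.

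\medskip\noindent\textbf{Step 4}: \textit{The element $x$.} By (a) the $c_{ji}$ are bounded, and by (b) at most five of them exceed $1$. So each $\Sigma_j$ contains a permutation with at most $p^{O(1)}$ cycles, all of the same length. This is a single cycle if all of the $c_{ji}$ equal $1$.

By (b) again, for all but five values of $j$, all $c_{ji}$ equal $1$ and $R_j$ is a Sylow subgroup of $I(U_b)$. For such $j$, the group $R_j\wr\Sigma_j$ is determined by the degree of $\Sigma_j$ and the isometry type of $U_b$. By Step 3 there are $p^{O(1)}$ such types. The group $W$ induces the full symmetric group on those $j$ with the same data, so by (a) there are at most $p^{O(1)}$ of them.

Thus $\prod_j\Sigma_j$ contains a permutation with at most $p^{O(1)}$ cycles of each length. Lift it to $x_1\in\hat P$ in such a way that, on each cycle, the first return map is an element of order $p$ in $Z(R_b)$. This element fixes no non-zero vector of $U_b$. So the eigenvalues of $x_1$ on a cycle of length $p^t$ have order $p^{t+1}$ and multiplicity at most $\dim U_b$. Hence $\gamma(x_1)\leq p^{O(1)}$. The image of $x_1$ in $I/\hat L$ has order dividing $p$, so $x=x_1^p$ lies in $P$, and $\gamma(x)\leq p\gamma(x_1)$.
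\end{proof}

\section{Stabilizers of Vectors}\label{sec:vectors}

In this section $M$ is an integer with $5\leq M\leq cp$. We start with a lemma on sets. Statements of this kind appear in work of Babai \cite{babai} and Sabatini \cite{sabatini}; we need polynomial dependence on $M$.

\begin{lem}\label{lem:sets} A transitive group $\Sigma$ with no alternating section of degree greater than $M$ has a set stabilizer whose orbits all have length at most $M^{O(1)}$.
\end{lem}
\begin{proof} Put $D=48M$. We may assume that the degree is at least $D$. Let $\Delta$ be a smallest block of size at least $D$, possibly the whole set. Its stabilizer induces a primitive group $\Pi$ on some $t$ sub-blocks, each of size less than $D$.

We choose subsets $X_1,\dots,X_D$ of $\Delta$ in different orbits of the stabilizer. If $t=O(M^4)$, we take any subsets of different sizes. Otherwise, by Theorem \ref{thm:perm}(ii), at most $|\Pi|2^{t-\sqrt t+1}\leq 2^{t-1}$ sets of sub-blocks have non-trivial stabilizer in $\Pi$. So $\Pi$ has at least $2^{t-1}/|\Pi|\geq D$ regular orbits on such sets, and we take the $X_i$ from these orbits.

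Colour the translates of $\Delta$ as in Theorem \ref{thm:perm}(i), and place a translate of $X_i$ in each block of colour $i$. The stabilizer of the union preserves the colouring, so fixes each block. In the second case it also fixes each sub-block.
\end{proof}

For $p'$-groups we have to record the action of the stabilizer, and not only its structure.

\begin{defn} Let $W$ be a $p'$-group and $V$ an $\Fp W$-module. For $i=0,1,2$, we write $(W,V)\in\Y_i(m)$ if $V$ embeds in a direct sum of modules $\Ind_{W_0}^WV_0$ with $|W:W_0|\leq m$, where
\begin{itemize}
\item if $i=0$, then $W_0$ acts trivially on $V_0$;
\item if $i=1$, then $W_0$ induces a cyclic group on $V_0$;
\item if $i=2$, then $V_0$ is a finite field on which $W_0$ induces a subgroup of $\GamL_1(V_0)$.
\end{itemize}
\end{defn}

These classes are closed under submodules and direct sums. By the Mackey formula they are also closed under restriction to subgroups.

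The next lemma uses the counting method familiar from work on base sizes, for example \cite{gss}.

\begin{lem}\label{lem:primitive} Let $K\in\E$ be a primitive irreducible subgroup of $\GL(V)$, where $V$ is an $\Fp$-space, and suppose that $K$ has no alternating section of degree greater than $M$. There are two $K$-orbits on $V$ whose stabilizers $W$ satisfy the following.
\begin{enumerate}
\item Every non-abelian composition factor $L$ of $W$ is a section of $\Sym(M^{O(1)})$ or has $r(L)=O(1)$.
\item The Sylow $p$-subgroups of $W$ have bounded derived length.
\item If $K$ is a $p'$-group, then $(W,V)\in\Y_2(p^{O(1)})$.
\end{enumerate}
\end{lem}
\begin{proof} Let $F=\mathbb F_q$ be maximal among the subfields of $\mathrm{End}(V)$ normalized by $K$. Put $e=\dim_FV$, $K_0=C_K(F)$ and $Z=K_0\cap F^\times$.

Let $N\leq K_0$ be normal in $K$. By primitivity $F[N]$ is a simple algebra, and by maximality its centre is $F$. In particular, $N\leq Z$ if $N$ is abelian. It follows that the Fitting subgroup $F(K_0)$ has class at most $2$, and that $C_{K_0}(F^*(K_0))=Z$. Let $d_0$ and $d_1,\dots,d_k$ be the degrees over $F$ of the irreducible constituents of $F(K_0)$ and of the components $L_1,\dots,L_k$ of $K_0$. Then $|F(K_0):Z|=d_0^2$, and $d_0d_1\cdots d_k$ divides $e$.

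Call $L_i$ \emph{alternating} if it covers $A_{m_i}$ with $m_i\geq9$. Let $m$ be the largest of the $m_i$, or $1$ if there are none, and put $f=e/m$. Omitting one component with $m_i=m$ if there is one, the product of the remaining degrees is at most $2f$. The group $K_0/Z$ embeds in the product of $\Aut(E(K_0))$ and $C_{\Aut(F(K_0))}(Z)$, and the latter has order $2^{O(\log^2d_0)}$. Since $\log_qm=O(1)$, Theorem \ref{thm:simple}(ii), (vi) gives
\begin{equation}\label{eq:order} \log_q|K|=O\bigl(m\log^2(4f)\bigr).\end{equation}

Let $g\in K_0$. The codimension of $C_V([g,t])$ is at most twice that of $C_V(g)$. If $g$ does not centralize $F(K_0)$, then some $[g,t]$ or $[g,t,t']$ is a non-identity scalar. If $g$ does not centralize $L_i$, then some $[g,t,t']$ is a non-central element of $L_i$; here $C_V(L_i)=0$. So the codimension of $C_V(g)$ over $F$ is at least $e/4$ in the first case, and at least $e/(4\alpha(L_i/Z(L_i)))$ in the second.

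We now split $F^*(K_0)$ into a product $A$ of alternating components and the product $R$ of $F(K_0)$ with the other components. Let $f_0$ be a large constant.

\medskip\noindent\textbf{Case 1}: $f\geq f_0$. Let $A$ be the product of the alternating components with $m_i^3>f$. There are at most four of them, and each has $m_i$ large and $d_i\leq m_i^4$. The components of $R$ have $\alpha=O(f^{1/3})$, by Theorem \ref{thm:simple}(ii), (iii). Thus each $g\in K_0\setminus C_{K_0}(R)$ has a fixed space of codimension at least $mf^{2/3}/O(1)$. By (\ref{eq:order}), these fixed spaces cover at most half of $V$, and $|K|<|V|/2$. We choose two orbits in the other half, so that $W\cap K_0\leq C_{K_0}(R)$.

\medskip\noindent\textbf{Case 2}: $f<f_0$. If $m$ is large compared with $f_0$, let $A$ be the unique component with $m_i=m$; it has $d_i\leq m^4$. Otherwise put $A=1$. The algebra $F[R]$ has bounded dimension, so $K_0/C_{K_0}(R)$ embeds in $\PGL_d(F)$ for a bounded $d$. If $K$ is a $p'$-group, then the estimates leading to (\ref{eq:order}) show that this quotient has bounded order. We choose the zero vector and any other orbit.

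\medskip In both cases $A$ and $R$ are normal in $K$, the group $C_{K_0}(R)/Z$ embeds in $\Aut(A)$, and $K/K_0$ is cyclic. This proves (i) and (ii).

For (iii), put $X=WAZ$, so that $AZ$ has bounded index in $X\cap K_0$. It suffices to treat $(X,V)$. We have $m<p$ if $A\neq1$. By Theorem \ref{thm:simple}(iv), $A=\prod A_{m_i}$, and $A^0=\prod A_{m_i-4}$ fixes a non-zero vector in each irreducible $A$-submodule. Thus $V$ is a summand of the module induced from $V_0=C_V(A^0)$, a module for $N_X(A^0)$. This subgroup has index at most $p^{16}$ in $X$.

Let $Y$ be the group induced on $V_0$ by $N_X(A^0)$, and let $Y_0$ be its $F$-linear part. Then $|Y_0:Z|$ is bounded. Choose $y$ generating $Y$ modulo $Y_0$. The subgroup $Y_1=\gen{Z,y}$ has bounded index in $Y$, and $Y_1\cap Y_0=\gen{Z,\psi}$ for a power $\psi$ of $y$. The algebra $F[\psi]$ is a product of boundedly many fields, which are permuted by $Y_1$.

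The stabilizer $Y_2$ of one such field $F'$ acts $F'$-semilinearly on the corresponding summand of $V_0$, and its $F'$-linear elements act as scalars. Together with $F'$ it therefore generates a crossed product algebra, which splits because $F'$ is finite. So this summand is a direct sum of $Y_2$-invariant $F'$-lines, proving (iii).
\end{proof}

\begin{prop}\label{prop:vector} Let $K\in\E$ have no alternating section of degree greater than $M$, and let $V$ be a faithful, completely reducible $\Fp K$-module. Some stabilizer $W=K_v$ satisfies (i)--(iii) of Lemma \ref{lem:primitive}.
\end{prop}
\begin{proof} Choosing a vector in each irreducible summand, we may assume that $V$ is irreducible. Write $V=\bigoplus_{i\in I}V_i$, where $K$ permutes the summands transitively and the stabilizer of $V_1$ is primitive on it. Take $u_1,u_2\in V_1$ from the two orbits of Lemma \ref{lem:primitive}, and $X\subseteq I$ as in Lemma \ref{lem:sets}. Let the $i$th component of $v$ be a translate of $u_1$ if $i\in X$, and of $u_2$ otherwise.

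Then $K_v$ stabilizes $X$, so its orbits on $I$ have length at most $M^{O(1)}\leq p^{O(1)}$. The stabilizer of $i$ in $K_v$ acts on $V_i$ as a subgroup of a conjugate of the stabilizer of $u_1$ or $u_2$. All three statements follow.
\end{proof}

\section{Coprime Action}\label{sec:coprime}

Let a $p'$-group $K$ act on a $p$-group $Q$. We write $\gr Q$ for the direct sum of the factors in a $K$-invariant subnormal series of $Q$ with elementary abelian factors. Up to isomorphism, this $\Fp K$-module does not depend on the series.

Let $\mathcal X$ and $\Y$ be classes of pairs $(W,V)$, with $W$ a $p'$-group, that are closed under restriction, submodules and direct sums. Write $\mathcal X\to\Y$ if, whenever $(W,V)\in\mathcal X$ with $V$ irreducible, there is $v\in V$ with $(W_v,V)\in\Y$. The same then holds for all $V$, on summing over the irreducible summands.

The following proposition is what makes our bounds independent of $p$. It says that one element of $Q$ does the work of one vector in $\gr Q$.

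\begin{prop}\label{prop:series} Suppose that $\mathcal X\to\Y$ and that $(K,\gr Q)\in\mathcal X$. There are $x\in Q$ and $K_1\leq K$ such that $C_{QK}(x)=C_Q(x)K_1$ and $(K_1,\gr C_Q(x))\in\Y$.
\end{prop}
\begin{proof} We use induction on $|Q|$. Let $Z$ be a minimal $K$-invariant subgroup of $Z(Q)$. Applying the result to $Q/Z$ gives an element $\bar x$ with centralizer $(C/Z)K_0$, where $C\leq Q$, $K_0\leq K$ and $(K_0,\gr(C/Z))\in\Y$. By coprime action, $\bar x$ has a lift $x_0$ fixed by $K_0$.

The map $g\mapsto[x_0,g]$ is a $K_0$-equivariant homomorphism $C\to Z$ with kernel $C_Q(x_0)$. Let $Z_1$ be its image, and write $Z=Z_1\times Z_2$ with $Z_2$ invariant under $K_0$. As $(K_0,Z_2)\in\mathcal X$, there is $v\in Z_2$ such that $K_1=(K_0)_v$ satisfies $(K_1,Z_2)\in\Y$.

Put $x=x_0v$. Its centralizer lies in $CK_0$. For $g\in C$ and $k\in K_0$ we have $x^{gk}=x_0[x_0,g]^kv^k$. This equals $x$ if and only if $[x_0,g]=1$ and $v^k=v$. Hence $C_{QK}(x)=C_Q(x)K_1$. Finally, as $K_1$-modules,
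\[ \gr C_Q(x)\oplus Z_1\cong\gr C\cong\gr(C/Z)\oplus Z_1\oplus Z_2.\]
So $\gr C_Q(x)\cong\gr(C/Z)\oplus Z_2$, which lies in $\Y$.
\end{proof}

\begin{lem}\label{lem:descend} For all $m$ we have the following.
\begin{enumerate}
\item $\Y_i(m)\to\Y_{i-1}(m^2)$ for $i=1,2$.
\item $\Y_0(m)\to\Y_0(m')$ for some $m'\geq 1$ with $m'(m'-1)\leq m(m-1)/p$.
\end{enumerate}
\end{lem}
\begin{proof} For (i), an irreducible $V$ embeds in a single module $\Ind_{W_0}^WV_0$, and we may take $V_0$ irreducible if $i=1$. Let $V_1\neq 0$ be the projection of $V$ to $V_0$.

If $|V_1|\leq m$, then a subgroup of index at most $m$ in $W_0$ fixes a non-zero linear form on $V_1$, and hence one on $V$. So $(W,V)\in\Y_0(m^2)$ already.

If $|V_1|>m$, then the kernels of the at most $m$ coordinate projections each have index greater than $m$, so do not cover $V$. Choose $v$ with every coordinate non-zero. The stabilizer of a coordinate in $W_v$ fixes a non-zero vector in that coordinate. In $\GamL_1$ the stabilizer of a non-zero vector is cyclic, and in an irreducible cyclic group it is trivial. Hence $(W_v,V)\in\Y_{i-1}(m)$.

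For (ii), the dual $V^*$ is spanned by a $W$-orbit $\Lambda$ of size at most $m$. Two distinct linear forms agree on a random vector with probability $1/p$. So for some $v$, at most $m(m-1)/p$ ordered pairs of distinct elements of $\Lambda$ agree on $v$. The forms in a $W_v$-orbit all agree on $v$, so each orbit has a length $s$ with $s(s-1)\leq m(m-1)/p$. Since $V$ embeds in the permutation module on $\Lambda$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coprime}] By Proposition \ref{prop:vector}, with $M=cp$, the class $\mathcal X$ of all pairs satisfies $\mathcal X\to\Y_2(p^b)$ for a constant $b$. By Lemma \ref{lem:descend}, two more arrows lead to $\Y_0(p^{4b})$, and a further $8b$ arrows lead to $\Y_0(1)$.

Apply Proposition \ref{prop:series} once for each arrow, each time inside the centralizer obtained so far. We get an abelian subgroup $A$ of $Q$ with at most $8b+3$ generators, such that $C_{QK}(A)=C_Q(A)K_1$ and $K_1$ acts trivially on $\gr C_Q(A)$. Then $K_1$ centralizes $C_Q(A)$. By Thompson's $A\times B$ lemma it centralizes $Q$, and so $K_1=1$.
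\end{proof}

Notice that the elements constructed form a complete core sequence.

\section{Groups of Characteristic $p$}\label{sec:charp}

The aim of this section is to prove the following.

\begin{thm}\label{thm:core} Every group of characteristic $p$ in $\E$ has a complete core sequence of bounded length.
\end{thm}

We first need a completely reducible module to which Proposition \ref{prop:vector} can be applied.

\begin{lem}\label{lem:module} Let $G$ have characteristic $p$, and put $Q=\Orth_p(G)$ and $K=G/Q$. There is a faithful, completely reducible $\Fp K$-module $V$ such that, for every $v\in V$, some $x\in Q$ satisfies $C_G(x)Q/Q\leq K_v$.
\end{lem}
\begin{proof} The module $Q/\Phi(Q)$ is faithful for $K$. It suffices to find a faithful, completely reducible quotient $V$ of a submodule of it, as we may then take $x$ to be a lift of $v$.

For each minimal normal subgroup $M_j$ of $K$, let $V_j$ be a minimal submodule on which $M_j$ acts non-trivially. Since $M_j=\Orth^p(M_j)$, we have $V_j=[V_j,M_j]$, and $R_j=C_{V_j}(M_j)$ is the unique maximal submodule of $V_j$. The sum of the $V_j$ is faithful. Write it as an irredundant sum over $j\in J$. It then maps onto $V=\bigoplus_{j\in J}V_j/R_j$.

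Suppose that a minimal normal subgroup $M$ acts trivially on $V$. For each $j\in J$ we have $M\neq M_j$, so $[M,M_j]=1$, and also $[V_j,M,M_j]=0$. By the three subgroups lemma, $M$ centralizes $[V_j,M_j]=V_j$. This contradicts the faithfulness of the sum.
\end{proof}

Let $d$ be the bound on $r(L)$ in Proposition \ref{prop:vector}(i). Let $\Sym(p^b)$ contain the symmetric group appearing there when $M=cp$. Let $\mathcal S$ be the class of non-abelian simple groups in $\E$ that are $p'$-groups, or have $r(L)\leq d$, or are sections of $\Sym(p^b)$. For primes below a suitable constant, we enlarge $d$ so that all sections of $\Sym(p^b)$ have $r(L)\leq d$.

Let $B$ be a constant that is large compared with $d$. We give the $p'$-groups in $\mathcal S$ \emph{level} $0$, and define the level of the others to be
\[
\begin{array}{ll}
|L|, &\text{if } r(L)\leq d\text{ and }|L|\leq B;\\
B+r(L), &\text{if } r(L)\leq d\text{ and }|L|>B;\\
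B+d+1, &\text{if } r(L)>d\text{ and $L$ is not alternating};\\
B+d+2+\lfloor\log(m/p)\rfloor, &\text{if } r(L)>d\text{ and }L=A_m.
\end{array}
\]
The level of a group is the largest level of its non-abelian composition factors, or $0$ if there are none. Levels are bounded, since $m<cp$ in the last line.

The last two lines occur only for large $p$. A group in the third line has a faithful permutation representation of degree at most $p^b$, so is of Lie type of rank $O(\log p)$. Its alternating sections therefore have degree $O(\log p)$, and are $p'$-groups. Hence the level does not increase on passing to sections.

\begin{lem}\label{lem:level} Let $L\in\mathcal S$ have level $j$, where $j\neq 0$ and $j\neq B+d+1$.
\begin{enumerate}
\item Each subgroup $X$ of $L$ has a normal subgroup $X_0$, trivial or simple of level $j$, such that $X/X_0$ has level less than $j$.
\item Each non-trivial irreducible $\Fp L$-module contains a vector $u\neq0$ such that $L_u$ has level less than $j$.
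\end{enumerate}
\end{lem}
\begin{proof} If $j\leq B$, then all proper subgroups have smaller level, and both parts are clear.

Suppose that $L=A_m$ is as in the last line. A composition factor of $X$ of level $j$ is $A_{m'}$ for some $m'>m/2$. It occurs in a primitive action of degree $t$ with $m'\leq t<2m'$, so on an orbit of $X$. By \cite[Theorem 1.1]{maroti}, this action contains $A_t$, and so $t=m'$. The remaining points number fewer than $m/2$, so $X$ contains the natural subgroup $A_{m'}$ as a normal subgroup. This proves (i).

For (ii), by Theorem \ref{thm:simple}(v) we need only consider the fully deleted permutation module. Choose a vector in which each entry occurs at most $c+2$ times. Its stabilizer is an extension of a $p'$-group by a group of order at most $p$, so has level $0$.

Finally, let $j=B+r$ with $r=r(L)\leq d$. Then $L$ is of Lie type, and we may suppose that $L\leq\PGL_r(F)$. If a subgroup of $\PGL_r(F)$ centralizes a non-identity element, then its derived subgroup is reducible, so it has no simple section $Y$ with $r(Y)=r$.

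Suppose that $X$ has a composition factor $Y$ of level $j$, and let $N$ be a minimal normal subgroup of $X$. Then $Y$ is not a section of $C_X(N)$. Assume that $N$ is abelian, of order $\ell^k$. If $\ell$ is the characteristic of $F$, then $X$ is reducible, which is impossible. Otherwise $Y$ is a section of $\GL_k(\ell)$, and either $k<r$, or $\ell=2$ and $k\leq4$. Neither is possible, so $N$ is non-abelian.

The non-abelian composition factors of $X/NC_X(N)$ have order at most $d!\leq B$. So $Y$ is a simple factor of $N$. As $Y$ centralizes no non-identity element, $X$ is almost simple with socle $Y$. This proves (i).

If $L$ is in characteristic $p$, let $u$ be fixed by a Sylow $p$-subgroup. Then $L_u$ lies in a proper parabolic subgroup, which is not almost simple, so has level less than $j$. Otherwise, as $B$ is large, the module has large dimension $e$, with $\log|L|=O(\log^2e)$ and $\alpha(L)=O(1)$. Then $|L|p^{e-e/\alpha(L)}<p^e$, so $L$ has a regular orbit.
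\end{proof}

\begin{lem}\label{lem:layer} Let $G$ have characteristic $p$. Suppose that $K=G/\Orth_p(G)$ is a section of a direct product of groups in $\mathcal S$, of levels between $1$ and $j$. Then $C_G(x)$ has level less than $j$ for some $x\in\Orth_p(G)$.
\end{lem}
\begin{proof} If $j=B+d+1$, apply Lemma \ref{lem:module} and Proposition \ref{prop:vector} with $M=O(\log p)$. As $p$ is large, $\Sym(M^{O(1)})$ is a $p'$-group, so $C_G(x)$ has level at most $B+d$.

Otherwise let $X$ be a subgroup of the direct product that maps onto $K$. Apply Lemma \ref{lem:level}(i) to each projection of $X$, and intersect $X$ with the product of the resulting subgroups. We obtain a normal subgroup that is a subdirect product of simple groups of level $j$, and the quotient has smaller level. So $K$ has a normal subgroup $L_1\times\dots\times L_k$, with each $L_i$ of level $j$, whose quotient has smaller level. Replacing $G$ by its preimage, we may assume that $K=L_1\times\dots\times L_k$.

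Let $V$ be as in Lemma \ref{lem:module}. Each irreducible summand of $V$ is a tensor product, over its endomorphism field, of modules $U_i$ for the $L_i$. Choose a non-zero $u_i\in U_i$, as in Lemma \ref{lem:level}(ii) if $U_i$ is non-trivial. The stabilizer of $\bigotimes u_i$ fixes the line through each $u_i$. So it projects into a cyclic extension of $(L_i)_{u_i}$. Let $v$ be the sum of these tensors. Each $L_i$ acts non-trivially on some summand, so $K_v$ has level less than $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}] By Lemma \ref{lem:module} and Proposition \ref{prop:vector}(i), after one step all non-abelian composition factors lie in $\mathcal S$. As levels are bounded, it suffices to bound the length $n_j$ needed for groups $G$ of level at most $j$, by induction on $j$.

After one more step we may assume that $G/\Orth_p(G)$ has Sylow $p$-subgroups of bounded derived length. Let $\Orth_p(G)=N_0\leq\dots\leq N_\ell=G$ be a series as in Theorem \ref{thm:local}(iv). Suppose that we have a core sequence whose centralizer $C$ meets $N_{i-1}$ in a $p$-group. Then $N=C\cap N_i$ has characteristic $p$, and $N/\Orth_p(N)$ is a section of $N_i/N_{i-1}$. We claim that $N$ has a complete core sequence of bounded length.

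If $N_i/N_{i-1}$ is a $p$-group there is nothing to prove. If it is a $p'$-group, the claim follows from Theorem \ref{thm:coprime} and the Schur--Zassenhaus theorem. Otherwise $j\geq 1$, and length $1+n_{j-1}$ suffices by Lemma \ref{lem:layer}.

Appending this sequence, we pass from $i-1$ to $i$. Since $\ell$ is bounded, so is $n_j$.
\end{proof}

\begin{cor}\label{cor:charp} Every group $G$ of characteristic $p$ has an abelian $p$-subgroup with boundedly many generators whose centralizer is a $p$-group.
\end{cor}
\begin{proof} By Corollary \ref{cor:topdown} there is a $p$-element $x$ with $C_G(x)\in\E$. Now apply Theorem \ref{thm:core} to $C_G(x)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:nilp}}

We first prove Theorem \ref{thm:main} for groups of characteristic $p$.

\begin{prop}\label{prop:maincharp} Let $G$ have characteristic $p$, and act transitively on $\Omega$, where $|\Omega|>1$ is prime to $p$. There is an abelian witness with boundedly many generators.
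\end{prop}
\begin{proof} Let $\Omega'$ be a quotient of $\Omega$. The fibres have size prime to $p$, so $\Omega^A$ maps onto $\Omega'^A$ for every $p$-subgroup $A$. A witness for $\Omega'$ is therefore one for $\Omega$, and we may assume that the action is primitive. Let $N$ be a minimal normal subgroup of the induced permutation group. By the O'Nan--Scott theorem there are two cases.

\medskip\noindent\textbf{Case 1}: \textit{$N$ is regular, or its point stabilizer is a product of full diagonal subgroups.} Then $N$ is a $p'$-group. It has a non-trivial irreducible character $\psi$ whose multiplicity in $\Bbbk\Omega$ is prime to $p$. In the regular case any non-trivial $\psi$ will do. In the diagonal case, take $\chi\otimes\bar\chi$ on two factors linked by a diagonal; it has multiplicity $1$.

Let $G_1$ be the inertia group of $\psi$ in $G$, and let $X$ be the $\psi$-homogeneous component of $\Bbbk\Omega$. Then $\Bbbk\oplus\Ind_{G_1}^GX$ is a summand of $\Bbbk\Omega$, and $\dim X$ is prime to $p$. As $G_1$ contains $\Orth_p(G)$, Corollary \ref{cor:charp} gives an abelian $A\leq G_1$, with boundedly many generators, for which $C_{G_1}(A)$ is a $p$-group. Since $X(A)\neq0$, Lemma \ref{lem:induced} shows that $A$ is a witness.

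\medskip\noindent\textbf{Case 2}: \textit{$N=L^k$ acts on $\Omega=\Delta^k$ in the product action, with $k\geq 1$.} Let $G_1$ be the stabilizer of the first coordinate. It has characteristic $p$, and induces on $\Delta$ an almost simple group with transitive socle $L$. Write $\Bbbk\Delta=\Bbbk\oplus X$. Then $\Bbbk\oplus\Ind_{G_1}^GX$ is a summand of $\Bbbk\Omega$. By Lemma \ref{lem:induced}, it suffices to find a witness for $G_1$ on $\Delta$.

By Proposition \ref{prop:twopoints} and Corollary \ref{cor:topdown}, and because $\Out(L)$ is soluble, there is a $p$-element $x\in G_1$ with $|\Delta^x|\geq2$ and $C_{G_1}(x)\in\E$. Let $x_1,\dots,x_n$ be a complete core sequence for $C_{G_1}(x)$, as in Theorem \ref{thm:core}. Put $A_i=\gen{x,x_1,\dots,x_i}$, and suppose that no $A_i$ is a witness.

A normal $p$-subgroup of a transitive group of degree prime to $p$ acts trivially. So by induction $\Delta^{A_i}=\Delta^x$ for all $i$. The $p$-group $C_{G_1}(A_n)$ is then transitive on $\Delta^x$, whose size is greater than $1$ and prime to $p$. This is a contradiction.
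\end{proof}

It remains to remove the components. Suppose that $\Orth_{p'}(G)=1$, write $E=E(G)=L_1\cdots L_k$, and use bars for images in $E/Z(E)$. Here $Z(E)$ is a $p$-group. For a $p$-subgroup $A$ of $E$, let $\bar A_i$ be the projection of $\bar A$ to $\bar L_i$. The image of $C_E(A)$ is a normal subgroup of $p$-power index in $\prod_iC_{\bar L_i}(\bar A_i)$. So by Theorem \ref{thm:local}(i), each $p$-component of $C_G(A)$ lies in some $L_i$, and maps onto a $p$-component of $C_{\bar L_i}(\bar A_i)$. We use this in both of the following proofs.

\begin{proof}[Proof of Theorem \ref{thm:main}] Suppose that there is a witness. If $A$ is an abelian active subgroup with boundedly many generators, then either $A$ is a witness and we are done, or by Proposition \ref{prop:persist} we may replace $G$ by $C_G(A)$. We do this twice, and factor out $\Orth_{p'}$ at each stage.

\medskip\noindent\textbf{Step 1}: \textit{We may assume that every $\bar L_i$ is $a$-moderate, for a constant $a$.} Take the active subgroup of Proposition \ref{prop:fstar}. Each $\bar P_i$ is a Sylow or essential subgroup of $\bar L_i$. Choose $x_i\in P_i$ whose image is as in Proposition \ref{prop:essential}, and take $A=\gen{x_1\cdots x_k}$.

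\medskip\noindent\textbf{Step 2}: \textit{We may assume that $G$ has characteristic $p$.} Consider the active subgroups $A\leq E$ with at most $2a$ generators, for which the preimage $B_i$ of each $\bar A_i$ in $L_i$ is abelian. The trivial subgroup is one. Choose $A$ with $|C_{\bar E}(\bar A)|$ least. As above, we may assume that $A$ is not a witness. We claim that $C=C_G(A)$ has no $p$-components.

Suppose that $K\leq L_1$ is a $p$-component of $C$. The abelian group $B=B_1\cdots B_k$ contains $A$, and is a normal $p$-subgroup of $C$. The group $K$ centralizes $\bar B$ and $Z(E)$, and is perfect, so centralizes $B$. Apply Propositions \ref{prop:persist} and \ref{prop:fstar} to $C/\Orth_{p'}(C)$. They give a $p$-element $y\in K$, not central modulo $\Orth_{p'}(C)$, such that $B\gen y$ is active for $C$. Hence $B\gen y$ is active for $G$.

If $\bar L_1$ is of Lie type in characteristic $p$, then $\bar A_1=1$ by Theorem \ref{thm:local}(ii), and we put $\bar D=\gen{\bar y}$. Otherwise, by Lemma \ref{lem:compress}, $\bar A_1\gen{\bar y}$ has a subgroup $\bar D$ with at most $2a$ generators and the same centralizer. Choose $2a$ elements of $B\gen y$ whose projections generate $\bar D$ and the $\bar A_i$ for $i>1$. They generate a subgroup of the kind considered, with a smaller centralizer in $\bar E$. This contradiction proves the claim.

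\medskip Now $G$ has characteristic $p$ and has a witness, so $|\Omega|>1$, and Proposition \ref{prop:maincharp} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nilp}] Again we may factor out $\Orth_{p'}$, and pass to the centralizer of an abelian $p$-subgroup with boundedly many generators. By Corollary \ref{cor:topdown} we may assume that $G\in\E$, so that the $\bar L_i$ are $a$-moderate for a constant $a$.

If $\bar L_i$ is of Lie type in characteristic $p$, let $B_i$ be the preimage of a subgroup $\bar A_i$ of order $p$. Otherwise let $B_i$ be an abelian $p$-subgroup of $L_i$ of largest order, so that $C_{\bar L_i}(\bar B_i)$ is $p$-soluble. In this case choose $\bar A_i\leq\bar B_i$ by Lemma \ref{lem:compress}. Some subgroup $A$ of $B_1\cdots B_k$ with at most $2a$ generators has the $\bar A_i$ as its projections. Then $C_G(A)$ has no $p$-components, and Corollary \ref{cor:charp} finishes the proof.
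\end{proof}

\section{Corollaries of Theorem \ref{thm:main}}

We start with the corollary stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:height}] That (v) implies (i) is the stable elements theorem, and (i) implies (ii) by the Atiyah--Hirzebruch spectral sequence. That (ii) implies (iii), and (iii) implies (iv), is explained in \cite[Sections 1 and 3]{bgh}, the latter using \cite[Theorem C]{hkr}.

Assume (iv), with $n$ greater than the constants in Theorems \ref{thm:main} and \ref{thm:nilp}. The kernel of $\phi$ contains no element of order $p$, so we may assume that $H\leq G$. Let $\Omega$ be the set of cosets of $H$. Condition (iv) says that $\Omega^A$ is non-empty, and that $C_G(A)$ is transitive on it, for every abelian $p$-subgroup $A$ with at most $n$ generators.

Take $A$ as in Theorem \ref{thm:nilp}, and put $C=C_G(A)$. The $p$-group $C/\Orth_{p'}(C)$ is transitive on the orbits of $\Orth_{p'}(C)$ in $\Omega^A$. Every $p$-element $y$ of $C$ fixes a point of $\Omega^A$, since $A\gen y$ has at most $n$ generators. A transitive group in which every element has a fixed point has degree $1$, so $\Orth_{p'}(C)$ is transitive on $\Omega^A$. Hence $|\Omega^A|$, and so $|\Omega|$, is prime to $p$. Theorem \ref{thm:main} now gives (v).
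\end{proof}

When the index is known to be prime to $p$, the map in (iv) is surjective, so control of fusion is detected by a single number.

\begin{cor} Let $n$ be as in Theorem \ref{thm:main}, and let $H\leq G$ have index prime to $p$. Then $H$ controls $p$-fusion in $G$ if and only if $H$ and $G$ have the same number of conjugacy classes of commuting $n$-tuples of $p$-elements.
\end{cor}

Finally, we record a case of Theorem \ref{thm:main} for abstract fusion systems.

\begin{cor} Let $\F_0\leq\F$ be saturated fusion systems on $S$, with $\F$ constrained, and let $n$ be as in Theorem \ref{thm:main}. If $\Hom_{\F_0}(A,S)=\Hom_\F(A,S)$ for all abelian $A\leq S$ with at most $n$ generators, then $\F_0=\F$.
\end{cor}
\begin{proof} Let $G$ be a model for $\F$, put $Q=\Orth_p(G)$, and let $H$ be the preimage in $G$ of $\Aut_{\F_0}(Q)$. By \cite[Lemma 4.1]{craven}, $Q$ is normal in $\F_0$. So every morphism of $\F_0$ extends to one preserving $Q$, and $\F_0\leq\F_S(H)$. By Theorem \ref{thm:main}, $H$ controls $p$-fusion in $G$, and so $\Aut_{\F_0}(Q)=\Aut_\F(Q)$.

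Let $\phi$ be a morphism of $\F$ defined on an overgroup of $Q$. By the extension axiom, $\phi|_Q$ extends in $\F_0$ to the same overgroup. The two extensions differ by conjugation by an element of $C_G(Q)=Z(Q)$, so $\phi$ lies in $\F_0$. Since $Q$ is normal in $\F$, we get $\F_0=\F$.
\end{proof}

\end{document}
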